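\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F_2}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathcal B}
\newcommand{\ii}{\mathbf i}
\newcommand{\Cb}{\overline C}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Sturm theory and Seifert's conjecture\\ on convex energy hypersurfaces}
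\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The convex form of Seifert's conjecture predicts $n$ brake orbits on every compact strictly convex hypersurface of $\R^{2n}$ that is invariant under reversal of the momenta. For $n\geq3$, earlier proofs require central symmetry, pinching or non-degeneracy.

Without these assumptions, we prove the conjecture for $n=3$ and find three brake orbits for every $n\geq3$. We prove the conjecture in all dimensions unless one brake orbit is resonant in two ways at once: four of its multipliers are roots of unity of even order, and its frequency is a positive rational combination of other brake frequencies. If there are finitely many brake orbits, two of them are irrationally elliptic. If they are moreover non-degenerate, their number is exactly $n$ plus a sum of absolute values of H\"ormander indices. The proofs combine Sturm-type index inequalities with Smith theory for time reversal.

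\vskip0.2truecm
\noindent\textbf{AMS Subject Classification:} 37J46, 53D12, 58E05, 70H12.
\vskip0.1truecm
\noindent\textbf{Keywords:} brake orbits, Seifert conjecture, Maslov index, H\"ormander index, Smith theory, linear stability.
\end{abstract}

\section*{Introduction}

A brake orbit of a mechanical system oscillates between two rest points on the boundary of the Hill region. Seifert \cite{Sei48} proved that one exists when this region is an $n$-dimensional ball, and he asked whether there are always $n$. Uncoupled oscillators with pairwise incommensurable frequencies have exactly that many. The question makes sense for any Hamiltonian that is even in the momenta. Its convex form, studied in \cite{LZZ06,LZ14a,LZ14b}, is the following.
\begin{quote}
\emph{Every compact strictly convex $C^2$ hypersurface $\Sigma\subset\R^{2n}$ that is invariant under $(p,q)\mapsto(-p,q)$ carries at least $n$ geometrically distinct brake orbits.}
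\end{quote}

One brake orbit exists by a theorem of Rabinowitz \cite{Rab87}, and Szulkin \cite{Szu89} found $n$ under a pinching condition. Under the extra symmetry $\Sigma=-\Sigma$, Long, Zhang and Zhu \cite{LZZ06} found two, and Liu and Zhang \cite{LZ14a,LZ14b} proved the conjecture. For $n=2$, Frauenfelder and Kang \cite{FK16} showed that there are two or infinitely many. The lower bound in the non-degenerate case was treated by Kim, Kim and Kwon \cite{KKK22} with wrapped Floer homology. For Hamiltonians quadratic in the momenta, with a possibly non-convex well, Giamb\`o, Giannoni and Piccione obtained two brake orbits \cite{GGP15} and announced $n$ in the preprint \cite{GGP20}; their approach rests on the Riemannian Jacobi metric. For a general convex $\Sigma$ and $n\geq3$, we are not aware of an earlier proof that there is even a second brake orbit.

The variational problem counts a brake orbit once for each of its iterates. Telling iterates apart is a task for symplectic Sturm theory \cite{Arn85}, which compares the indices given by different Lagrangian boundary conditions. Barutello, Offin, Portaluri and Wu \cite{BOPW20} developed such comparisons and the related iteration inequalities through the H\"ormander index, with symmetric periodic orbits among their motivations. That paper is our starting point. Index estimates alone are not enough, because one also needs a supply of critical points. When $\Sigma=-\Sigma$ these come from the free antipodal action. In general the only symmetry is time reversal, which fixes every even iterate.

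We make use of these fixed points. The fixed set of time reversal in the sublevel set at action $2a$ is a copy of the sublevel set at action $a$. From this we deduce in Theorem~\ref{thm:sphere} that, if there are finitely many brake orbits, every regular sublevel set is a mod $2$ homology sphere. A Borsuk--Ulam argument, repeated along the iterates $k,2k,4k,\dots$, then controls how much the dimension of this sphere can jump (Theorem~\ref{thm:jump}).

The main result is Theorem~\ref{thm:main}. It has the following consequences for every $\Sigma$ as in the conjecture, with $n\geq2$.
\begin{itemize}
\item There are at least $\min\{n,3\}$ brake orbits. In particular the conjecture is true in $\R^6$ (Corollary~\ref{cor:three}).
\item There are at least $n$ brake orbits, unless one of them has both of the following properties. At least four of its multipliers are roots of unity of even order, and its frequency is a positive rational combination of the frequencies of other brake orbits (Corollary~\ref{cor:n}).
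\item If there are finitely many brake orbits, two of them are irrationally elliptic (Corollary~\ref{cor:elliptic}).
\item If there are finitely many and all are non-degenerate, their number is $n+\sum_x|s(x)|$, where $s(x)$ is a H\"ormander index. If also $\Sigma=-\Sigma$, there are exactly $n$ (Corollary~\ref{cor:count}).
\end{itemize}
We do not settle the doubly resonant case for $n\geq4$, so the conjecture is not proved in full. Remark~\ref{rem:open} explains the obstacle.

Several ideas come from the theory of closed orbits. The variational setting is that of Ekeland and Hofer \cite{EH87,Eke90}. Our recurrence lemma is a form of the common index jump of Long and Zhu \cite{LZ02}. The use of Smith inequalities together with a bound on the lifetime of homology classes is due to Shelukhin \cite{She22}. \c{C}ineli, Ginzburg and G\"urel \cite{CGG24} used it to show that filtered symplectic homology is one-dimensional for dynamically convex Reeb flows with finitely many closed orbits; see also \cite{CGG26}. Theorem~\ref{thm:sphere} is modelled on their result. In our setting there is no circle action, only the prime $2$ is available, the Euler characteristic changes with the level, and there may be infinitely many closed orbits that are not brake orbits. Sections~\ref{sec:sphere} and~\ref{sec:jump} deal with these differences.

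\tableofcontents

\subsection*{Notation}
\begin{itemize}
\item[-] Throughout, $n\geq2$. On $\R^{2n}$ we set $J(p,q)=(-q,p)$ and $N(p,q)=(-p,q)$. The fixed space of $N$ is the Neumann Lagrangian $L=\{p=0\}$, and $L^\perp=JL$.
\item[-] Homology and cohomology have coefficients in $\F$. The \emph{rank} of a graded vector space is its total dimension.
\item[-] $\ii$ is the imaginary unit used to complexify $\R^{2n}$.
\end{itemize}

\section{Variational framework and critical groups}\label{sec:var}

In this section we describe brake orbits as critical points and record what iteration does to their local homology. Our basic references are \cite{EH87,Eke90,MW89}.

\begin{defn}
A \emph{reversible convex hypersurface} is a compact $C^2$ hypersurface $\Sigma\subset\R^{2n}$ that bounds a convex body, has positive definite second fundamental form and satisfies $N\Sigma=\Sigma$. A \emph{brake orbit} is a closed characteristic of $\Sigma$, regarded as a set, that meets $L$.
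\end{defn}

After a translation along $L$ the origin lies inside $\Sigma$. Write $\Sigma=H^{-1}(1)$, with $H$ positively homogeneous of degree two. Then $H\circ N=H$ and $H''>0$ away from the origin. The characteristics are the solutions on $\Sigma$ of
\begin{equation}\label{eq:ham}
z'=J\nabla H(z).
\end{equation}
The period of a closed solution equals its action.

A \emph{chord} $y$ of \emph{length} $a>0$ is a solution $z:[0,a]\to\Sigma$ with $z(0),z(a)\in L$. Its extension to $\R$ satisfies $z(-t)=Nz(t)$ and $z(t+2a)=z(t)$. The restriction of $z$ to $[0,ma]$ is the \emph{iterate} $y^m$, and $t\mapsto Nz(a-t)$ is the \emph{reverse} of $y$.

A brake orbit $x$ of minimal period $2\ell$ meets $L$ in exactly two points. They are the initial points of two chords $x_+,x_-$ of length $\ell$. Every chord is uniquely of the form $x_\pm^k$. Reversal exchanges $x_+^k$ and $x_-^k$ when $k$ is odd, and fixes each of them when $k$ is even. We call $1/\ell$ the \emph{frequency} of $x$.

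Put $B(t)=H''(z(t))$ along $x_+$, and let $P$ be the monodromy of $\zeta'=JB\zeta$ over $[0,2\ell]$. Its eigenvalues are the \emph{multipliers} of $x$. Both $z$ and $z'$ are periodic solutions of this linear system, so two multipliers equal $1$.

\begin{defn}
We denote by $2\rho(x)$ the number of multipliers of $x$ that are roots of unity of even order, counted with algebraic multiplicity. The orbit $x$ is \emph{irrationally elliptic} if $P$ is diagonalizable over $\C$ and $2n-2$ of its eigenvalues lie on the unit circle and are not roots of unity.
\end{defn}

\subsection{The dual action functional}

For $a>0$ let
\[
E_a=\Big\{u\in L^2([0,a],\R^{2n}):\int_0^au\in JL\Big\},\qquad \zeta_u(t)=\int_0^tJu .
\]
The quadratic form $\int\langle\zeta_u,u\rangle$ is additive under the concatenation $E_a\times E_b\to E_{a+b}$, because $\zeta_u(a)\in L$ is orthogonal to $JL$. Let $H^*$ be the Legendre transform of $H$. On $E=E_1$ we set
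\[
\Psi_a(u)=\int_0^1\Big(H^*(u)-\frac a2\langle\zeta_u,u\rangle\Big)dt,\qquad
X_a=\{\Psi_a<0\},\qquad \HH_*(a)=H_*(E,X_a).
\]
The open cones $X_a$ increase with $a$. They are empty for small $a$ and non-empty for large $a$.

A point $u\neq0$ is critical for $\Psi_a$ exactly when $\nabla H^*(u)-a\zeta_u$ is a constant in $L$. In that case $z(t)=\nabla H^*(u(t/a))$ solves \eqref{eq:ham} and has its endpoints in $L$. So the rays of critical points of $\Psi_a$ correspond bijectively to the chords of length $a$. We call $a>0$ \emph{regular} if it is not the length of a chord.

After rescaling time, the second variation at a chord $y$ is
\begin{equation}\label{eq:form}
Q_y(u)=\int_0^a\big(\langle B^{-1}u,u\rangle-\langle\zeta_u,u\rangle\big)dt,\qquad u\in E_a .
\end{equation}
Its kernel contains $\nabla H(z)$. We let $i(y)$ be the Morse index of $Q_y$ and put $\nu(y)=\dim\ker Q_y-1$. A brake orbit $x$ is \emph{non-degenerate} if $\nu(x_\pm^k)=0$ for all $k$.

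We extend $u\in E$ to $\R$ by $u(-t)=Nu(t)$ and $u(t+2)=u(t)$. Then
\[
u=\sum_{j\neq0}e^{j\pi tJ}\xi_j\quad(\xi_j\in L),\qquad
\int_0^1\langle\zeta_u,u\rangle=\sum_{j\neq0}\frac{|\xi_j|^2}{j\pi}.
\]
Reversal and iteration are given by the isometries $(\tau u)(t)=u(t+1)$ and $(I_mu)(t)=u(mt)$. They satisfy
\begin{equation}\label{eq:iter}
\Psi_a\circ\tau=\Psi_a,\qquad \Psi_{ma}\circ I_m=\Psi_a,\qquad
\nabla\Psi_{ma}\circ I_m=I_m\circ\nabla\Psi_a,\qquad \operatorname{Fix}\tau=I_2E .
\end{equation}

We next pass to finite dimension, as in \cite{EH87}. Let $c_0>0$ satisfy $(H^*)''\geq c_0$. Fix $a_0$ and an integer $M$ with $a_0<c_0\pi(M+1)$, and let $V\subset E$ be spanned by the modes $1\leq j\leq M$. For $a\leq a_0$ put
\[
\psi_a(v)=\min_{w\in V^\perp}\Psi_a(v+w),\qquad Y_a=\{v\in V:\psi_a(v)<0\}.
\]

\begin{lem}\label{lem:reduction}
\begin{enumerate}
\item The projection $(E,X_a)\to(V,Y_a)$ is a homotopy equivalence of pairs.
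\item There is a $\tau$-invariant $C^1$ function $R$ on $Y_{a_0}$, homogeneous of degree zero, with $Y_a=\{R<a\}$. On the unit sphere $S$ of $V$, the sets $\{R\leq a\}$ with $a<a_0$ are compact. The critical points of $R|_S$ are the chords of length less than $a_0$, and the critical values are their lengths.
\item Near a chord $y$ the function $R|_S$ is $C^2$, with Morse index $i(y)$ and nullity $\nu(y)$.
\item The gradient of $R$ is tangent to $V\cap I_mE$, and $m^{-1}R\circ I_m$ is the function attached in the same way to $a_0/m$ and $\lfloor M/m\rfloor$.
\end{enumerate}
\end{lem}

\begin{proof}
By the choice of $M$, the functional $\Psi_a$ is uniformly convex on each $v+V^\perp$. Its minimizer $u_a(v)$ there is unique, homogeneous, $\tau$-equivariant and locally Lipschitz in $(a,v)$. The linear homotopy to $u_a(v)$ proves (1).

The function $\psi$ is $C^1$ in $(a,v)$. With $u=u_a(v)$ we have
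\[
\nabla\psi_a(v)=\nabla\Psi_a(u),\qquad \partial_a\psi_a(v)=-\frac12\int_0^1\langle\zeta_u,u\rangle .
\]
For $v\neq0$ we have $\psi_0(v)>0$, and $\partial_a\psi_a(v)<0$ whenever $\psi_a(v)\leq0$. So the equation $\psi_{R(v)}(v)=0$ defines $R$, and (2) follows.

At a chord, $u$ is continuous and nowhere zero. The equation for $u_a(v)$ is therefore of class $C^1$ on the continuous functions near $u$. Its linearization along $V^\perp$ is Fredholm of index zero, and it is injective by uniform convexity. By the implicit function theorem, $u_a(v)$ is a $C^1$ map with values in $C^0$. Hence $\psi$ and $R$ are $C^2$ near the chord. The Hessian of $\psi_a$ is obtained by minimizing the second variation along $V^\perp$, so it has the index and nullity of $Q_y$. The Hessian of $R$ is a positive multiple of it, and restriction to $S$ removes the radial null direction. This proves (3).

Finally, let $v\in V\cap I_mE$. By \eqref{eq:iter}, the minimizer of $\Psi_a$ on $v+(V^\perp\cap I_mE)$ is critical on $v+V^\perp$, so it equals $u_a(v)$. This gives (4).
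\end{proof}

\subsection{Critical groups and their iteration}

\emph{From now until the end of the proof of Theorem~\ref{thm:main} we assume that $\Sigma$ has finitely many brake orbits.} Then the lengths of chords form a discrete set, and all critical points of $R|_S$ are isolated.

Let $C_*(y)$ be the critical group of $R|_S$ at a chord $y$ of length $c$ (see Appendix~\ref{app:critical}). Put $Z=\{u\neq0:\Psi_c(u)\leq0\}$. The linear homotopy used above identifies $C_*(y)$ with the homology of $Z$ relative to the complement of the ray of $y$. So $C_*(y)$ does not depend on the reduction. Writing $c\pm$ for $c\pm\varepsilon$ with $\varepsilon$ small, we have
\begin{equation}\label{eq:sum}
H_*(X_{c+},X_{c-})=\bigoplus_{y\text{ of length }c}C_*(y).
\end{equation}
The \emph{rank} and the \emph{degrees} of $y$ are those of $C_*(y)$. We also use the normalized group $\Cb_*(y)=C_{*+i(y)}(y)$. It has finite rank and is supported in $[0,\nu(y)]$.

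\begin{prop}\label{prop:local}
Let $y$ be a chord and put $r=\nu(y^2)-\nu(y)$.
\begin{enumerate}
\item If $\nu(y^m)=\nu(y)$, then $\Cb_*(y^m)\cong\Cb_*(y)$.
\item The rank of $y^2$ is at least the rank of $y$, and has the same parity.
\item Suppose the two ranks are equal. List the degrees of $\Cb_*(y)$ and $\Cb_*(y^2)$ in increasing order, with multiplicity, as $\mu_t$ and $\mu_t'$. Then $\mu_t\leq\mu_t'\leq\mu_t+r$.
\item If $y$ has rank $0$ and $y^2$ has rank $2$, the two degrees of $y^2$ differ by at most $r-1$.
\end{enumerate}
\end{prop}

\begin{proof}
The group $\Cb_*(y)$ is the critical group of the reduced function on the kernel of the Hessian. By Lemma~\ref{lem:reduction}(4) and (A2) of Appendix~\ref{app:critical}, the reduced function of $y$ is, up to a positive factor, the restriction of that of $y^m$ to a subspace of dimension $\nu(y)$. This proves (1). For $m=2$ that subspace is the fixed space of $\tau$, of codimension $r$, and the reduced function is $\tau$-invariant. Apply Proposition~\ref{prop:smith} to an invariant local pair to obtain (2)--(4).
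\end{proof}

The last result of this section bounds the lifetime of a homology class.

\begin{lem}\label{lem:life}
Fix $T_0$ with $X_{T_0}\neq\emptyset$. For every $a>0$ the map $\HH_*(a)\to\HH_*(a+T_0)$ is zero.
\end{lem}

\begin{proof}
Since $X_{a+T_0}\neq\emptyset$, it suffices to show that $X_a\hookrightarrow X_{a+T_0}$ is null-homotopic. Rescaling time identifies $X_{a+T_0}$ with the subset of $E_{a+T_0}$ on which
\[
\Phi(u)=\int_0^{a+T_0}\Big(H^*(u)-\frac12\langle\zeta_u,u\rangle\Big)dt
\]
is negative. For $u\in X_a$ and $b\in[a,a+T_0]$, let $u_b$ be $u(\cdot/b)$ on $[0,b]$, extended by zero. Then $\Phi(u_b)=b\Psi_b(u)<0$. So the inclusion is homotopic to $u\mapsto u_a$.

Choose $v$ supported in $[a,a+T_0]$ with $\Phi(v)<0$. By additivity under concatenation,
\[
\Phi\big((1-s)u_a+sv\big)=(1-s)^2\Phi(u_a)+s^2\Phi(v)<0\qquad(0\leq s\leq1).
\]
This contracts the map to the point $v$.
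\end{proof}

\section{Sturm inequalities and iteration of chords}\label{sec:sturm}

This section contains the index estimates. They belong to the circle of ideas of \cite{BOPW20,Eke90,LZ14a,LZ02}. We give direct proofs, since we need the exact constants at degenerate chords.

Along a chord $y$ of length $a$ consider the eigenvalue problem
\begin{equation}\label{eq:eigen}
-J\zeta'=\lambda B(t)\zeta,\qquad \zeta(0),\zeta(a)\in L .
\end{equation}
It is self-adjoint with compact resolvent for the product $\int\langle B\cdot,\cdot\rangle$, and its kernel consists of the constants in $L$. Hence the functions $B\zeta$, for eigenfunctions with $\lambda\neq0$, form a basis of $E_a$. This basis diagonalizes \eqref{eq:form}, and $Q_y(\lambda B\zeta)=\lambda(\lambda-1)\int\langle B\zeta,\zeta\rangle$. Therefore $i(y)$ is the number of eigenvalues in $(0,1)$, and $\nu(y)+1\leq n$ is the multiplicity of the eigenvalue $1$.

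\subsection{A Bott-type formula and an alternation inequality}

Let $x$ be a brake orbit of period $2\ell$. For $\theta\in\R$, let $I(\theta)$ be the number of eigenvalues in $(0,1)$ of the complex problem
\begin{equation}\label{eq:theta}
-J\zeta'=\lambda B(t)\zeta,\qquad \zeta(t+2\ell)=e^{2\pi\ii\theta}\zeta(t).
\end{equation}
Put $\epsilon_k=1$ for even $k$ and $\epsilon_k=0$ for odd $k$.

\begin{lem}\label{lem:bott}
There are non-negative integers $i(x),\nu(x),i_\pm,\nu_\pm$ such that, for all $k\geq1$,
\begin{align}
i(x_\pm^k)&=i(x)+\epsilon_ki_\pm+\sum_{0<m<k/2}I(m/k),\label{eq:bott-i}\\
\nu(x_\pm^k)&=\nu(x)+\epsilon_k\nu_\pm+\sum_{0<m<k/2}\dim_\C\ker\big(P-e^{2\pi\ii m/k}\big).\label{eq:bott-nu}
\end{align}
If $k_0$ is the largest odd divisor of $k$, then
\begin{equation}\label{eq:rho}
\nu(x_\pm^k)-\nu(x_\pm^{k_0})\leq\rho(x).
\end{equation}
\end{lem}

\begin{proof}
Fix $\lambda$. The eigenfunctions for $x_+^k$ are the $2k\ell$-periodic solutions fixed by the reflection $\zeta(t)\mapsto N\zeta(-t)$. For $x_-^k$ one uses $\zeta(t)\mapsto N\zeta(2\ell-t)$ instead.

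The complex $2k\ell$-periodic solutions split into the solution spaces $F_\theta$ of \eqref{eq:theta}, with $\theta\in\frac1k\Z/\Z$. Each reflection exchanges $F_\theta$ and $F_{-\theta}$. The two reflections agree on $F_0$ and are opposite on $F_{1/2}$. Counting fixed vectors gives \eqref{eq:bott-i} and \eqref{eq:bott-nu}, with
\[
\nu_+=\dim\big(\ker(P+1)\cap L\big),\qquad \nu_-=\dim\big(\ker(P+1)\cap JL\big).
\]
These two spaces are isotropic in the generalized eigenspace of $-1$, which is symplectic. So $\nu_\pm$ is at most half the algebraic multiplicity of $-1$. The $k$-th roots of unity that are not $k_0$-th roots have even order, and \eqref{eq:rho} follows.
\end{proof}

\begin{defn}
The \emph{H\"ormander index} of $x$ is $s(x)=i(x_+^2)-i(x_-^2)=i_+-i_-$. Its sign depends on the labelling of the two chords.
\end{defn}

This number compares the boundary conditions $L\times JL$ and $JL\times L$ for a single linear system on $[0,\ell]$, which explains the name; compare \cite{BOPW20,FvK14}. By Lemma~\ref{lem:bott}, each of the differences
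\begin{equation}\label{eq:even}
i(x_+^k)-i(x_-^k),\qquad \nu(x_+^k)-\nu(x_-^k)
\end{equation}
takes the same value for all even $k$.

Let $\BB$ consist of $1/2$ and of those $\beta\in(0,1/2)$ for which $e^{2\pi\ii\beta}$ is a multiplier. The eigenvalues of \eqref{eq:theta} depend continuously on $\theta$, and none vanishes for $\theta\notin\Z$. So $I$ is locally constant on $(0,1/2)\setminus\BB$. Put $c_{1/2}=I(\frac12-)$, and $c_\beta=I(\beta-)-I(\beta+)$ for the other $\beta\in\BB$. Then
\begin{equation}\label{eq:cbeta}
\sum_{\beta\in\BB}c_\beta=I(0+),\qquad |c_\beta|\leq\dim_\C\ker(P-e^{2\pi\ii\beta})\quad(\beta<1/2).
\end{equation}
Formula \eqref{eq:bott-i} becomes
\begin{equation}\label{eq:ceil}
i(x_\pm^k)=i(x)+\sum_{\beta\in\BB}c_\beta\big(\lceil k\beta\rceil-1\big)+\pi_\pm(k).
\end{equation}
Here $\pi_\pm(k)$ depends only on the set $\{\beta\in\BB:k\beta\in\Z\}$, and vanishes when that set is empty. In particular $i(x_\pm^k)/k$ converges to the \emph{mean index} $\Delta=\sum c_\beta\beta$.

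\begin{prop}\label{prop:sturm}
For every brake orbit $x$ and every $k\geq1$,
\begin{equation}\label{eq:alternation}
i(x_\pm^k)+\nu(x_\pm^k)+1\leq k\Delta\leq i(x_\pm^k)+n .
\end{equation}
Moreover $I(0+)\geq i(x)+n+1$.
\end{prop}

\begin{proof}
Let $y=x_\pm^k$ have length $a$. The concatenations of $m$ elements of $E_a$ form a subspace of codimension $(m-1)n$ in $E_{ma}$. On this subspace $Q_{y^m}$ is the direct sum of $m$ forms, each belonging to $y$ or to its reverse. Hence
\[
m\big(i(y)+\nu(y)+1\big)\leq i(y^m)+n,\qquad i(y^m)\leq m\,i(y)+(m-1)n .
\]
Divide by $m$ and let $m\to\infty$ to get \eqref{eq:alternation}.

For the second claim, substitute $\zeta=e^{\pi\ii\theta t/\ell}\eta$ in \eqref{eq:theta}. This gives the periodic problem
\[
-J\eta'-\frac{\pi\theta}{\ell}\,\ii J\eta=\lambda B\eta .
\]
It is an analytic self-adjoint family. At $\theta=0$, the derivatives of the eigenvalues issuing from an eigenspace have the signs of the Hermitian form $\int\langle-\ii J\eta,\eta\rangle$ on that eigenspace.

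For $\lambda=0$ the eigenspace consists of the constants, and the form has signature $(n,n)$. So $n$ eigenvalues enter $(0,1)$ when $\theta$ becomes positive. For $\lambda=1$ the eigenspace contains $z\pm\ii z'$. The form takes opposite non-zero values on these two vectors, since $\langle Jz,z'\rangle=2$. So at least one more eigenvalue enters $(0,1)$. Finally, the periodic problem has at least $i(x)$ eigenvalues in $(0,1)$, and these persist.
\end{proof}

Put $\sigma=\Delta/\ell$. By \eqref{eq:alternation}, $\sigma>0$, and
\begin{equation}\label{eq:window}
\text{the degrees of a chord of $x$ of length $c$ lie in }[\sigma c-n,\ \sigma c-1].
\end{equation}

\subsection{Recurrent times}

We now consider all the brake orbits together, and attach an index $j$ to the quantities belonging to $x_j$. Fix a positive integer $K$ such that $K\beta\in\Z$ for all rational $\beta\in\bigcup_j\BB_j$. It is even. By \eqref{eq:bott-nu} and Proposition~\ref{prop:local}(1),
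\begin{equation}\label{eq:periodic}
\nu(x_{j,\pm}^k)\text{ and }\Cb_*(x_{j,\pm}^k)\text{ depend on $k$ only through }\gcd(k,K).
\end{equation}

\begin{defn}
Let $0<\eta<1$ with $2\eta<\min_j\ell_j$. A number $T>0$ is \emph{$\eta$-recurrent} if there are positive multiples $k_j$ of $K$ such that
\[
|T-k_j\ell_j|<\eta,\qquad \dist(k_j\beta,2\Z)<\eta\qquad\text{for all $j$ and all }\beta\in\BB_j .
\]
We let $m_{j\beta}$ be the even integer nearest to $k_j\beta$, and define the even integer $D_j=\sum_\beta c_{j\beta}m_{j\beta}$.
\end{defn}

Let $\Xi$ be the finite set of the numbers $1/(K\ell_j)$ and $\beta/(2\ell_j)$, with $\beta\in\BB_j$. A large $T$ is $\eta$-recurrent as soon as all $T\xi$, $\xi\in\Xi$, are close enough to integers. A linear flow on a torus is uniformly recurrent. So, for each $\eta$, every sufficiently long interval of positive numbers contains an $\eta$-recurrent time.

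\begin{lem}\label{lem:rec}
Given $l_0$, the following holds for all sufficiently small $\eta$ and all $\eta$-recurrent $T$.
\begin{enumerate}
\item[(R1)] $i(x_{j,\pm}^{k_j+l})=D_j+i(x_{j,\pm}^l)$ for $1\leq l\leq l_0$.
\item[(R2)] $i(x_{j,\pm}^{k_j-1})\leq D_j-n-1$.
\item[(R3)] $i(x_{j,\pm}^{k_j})\geq D_j-n$, and $i(x_{j,\pm}^k)+\nu(x_{j,\pm}^k)\leq D_j-1$ for $k\leq k_j$.
\item[(R4)] $D_j=D_{j'}$ whenever $\sigma_j=\sigma_{j'}$.
\end{enumerate}
\end{lem}

\begin{proof}
For rational $\beta$ we have $k_j\beta=m_{j\beta}$. So, for small $\eta$, all $\beta$ and $0<|l|\leq l_0$,
\[
\lceil(k_j+l)\beta\rceil=m_{j\beta}+\lceil l\beta\rceil .
\]
Now \eqref{eq:ceil} gives (R1). For $l=-1$ it gives $i(x_{j,\pm}^{k_j-1})=D_j+i(x_j)-I_j(0+)$, and (R2) follows from Proposition~\ref{prop:sturm}.

Both $D_j-k_j\Delta_j$ and $D_j-\sigma_jT$ are $O(\eta)$, uniformly in $T$. Since indices and the $D_j$ are integers, the first estimate and \eqref{eq:alternation} give (R3), and the second gives (R4).
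\end{proof}

\section{The sublevel sets are homology spheres}\label{sec:sphere}

We now determine the rank of $\HH_*(a)$. No non-degeneracy is assumed.

\begin{thm}\label{thm:sphere}
If $\Sigma$ has finitely many brake orbits, then $\HH_*(a)$ has rank one for every regular $a$.
\end{thm}

\begin{proof}
Let $b(a)$ and $\chi(a)$ be the rank and the Euler characteristic of $\HH_*(a)$. Decompose the persistence module $a\mapsto\HH_*(a)$ into intervals, called bars. One bar, of degree $0$, begins at $0$. By \eqref{eq:sum} and the exact sequence of a triple, the total dimension of the groups $C_m(y)$ of length $c$ is the number of bars of degree $m$ ending at $c$, plus the number of bars of degree $m+1$ beginning at $c$.

By Lemma~\ref{lem:life}, every bar has length at most $T_0$. The ranks of the chords are bounded by \eqref{eq:periodic}, and so is the number of chords with length in an interval of length $T_0$. Hence $b$ and $\chi$ are bounded.

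Choose a regular $a_*$ at which $\chi$ is maximal. Choose $l_0$ with $l_0\min_j\ell_j>T_0+a_*+2$. Take $\eta$ as in Lemma~\ref{lem:rec}, and smaller than the distance from $a_*$ to $0$ and to the lengths of chords. Let $T$ be $\eta$-recurrent and large. Then $T+\eta$ and $T+a_*$ are regular.

\smallskip
\emph{Step 1: $\chi(T+\eta)=b(T+\eta)$.} Consider a bar of degree $m$ containing $T+\eta$. It begins at a chord $x_{j,\pm}^k$ with $k\leq k_j$ and $C_{m-1}\neq0$. By (R3), $m\leq D_j$. It ends at a chord $x_{j',\pm}^{k_{j'}+l}$ with $1\leq l\leq l_0$ and $C_m\neq0$. By (R1), $m\geq D_{j'}$.

Both chords have length $T+O(1)$, so \eqref{eq:window} gives $m=\sigma_jT+O(1)=\sigma_{j'}T+O(1)$. For large $T$ this forces $\sigma_j=\sigma_{j'}$. By (R4), $m=D_j=D_{j'}$. Thus $\HH_*(T+\eta)$ is supported in even degrees.

\smallskip
\emph{Step 2: $b(T+\eta)\leq1$.} We have $\chi(a)=1-\sum\chi(C_*(y))$, summed over the chords of length less than $a$. The chords with length between $T+\eta$ and $T+a_*$ are the $x_{j,\pm}^{k_j+l}$ with $0<l\ell_j<a_*$. By (R1) and \eqref{eq:periodic}, their critical groups are those of $x_{j,\pm}^l$, shifted by the even number $D_j$. Therefore
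\[
\chi(T+a_*)-\chi(T+\eta)=\chi(a_*)-1 .
\]
Since $\chi(T+a_*)\leq\chi(a_*)$, we get $\chi(T+\eta)\leq1$. Now apply Step 1.

\smallskip
\emph{Step 3.} If $2a$ is regular, so is $a$. By Lemma~\ref{lem:reduction}(4), the fixed set of $\tau$ in $(V,Y_{2a})$ has homology $\HH_*(a)$. Proposition~\ref{prop:smith} gives $b(2a)\geq b(a)$. As $b=1$ near $0$, it follows that $b\geq1$ everywhere.

Suppose that $b\geq2$ on an open interval $U$. Then $b\geq2$ at every regular point of $2^hU$, for all $h$. For large $h$ this interval contains a point $T+\eta$ as in Step 2. This is a contradiction.
\end{proof}

\begin{defn}
Let $d(a)$ be the degree in which $\HH_*(a)$ is non-zero. A level $c$ is \emph{visible} if some chord of length $c$ has positive rank. The \emph{jump} at $c$ is $w(c)=d(c+)-d(c-)$.
\end{defn}

The function $d$ changes only at visible levels. At such a level one bar ends and one begins, so
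\begin{equation}\label{eq:two}
\text{the group \eqref{eq:sum} has rank two, with degrees $d(c-)$ and $d(c+)-1$.}
\end{equation}
Consecutive visible levels are at most $T_0$ apart.

\section{Crossing a critical level}\label{sec:jump}

At an odd iterate the two chords are exchanged by $\tau$, so the jump at a visible level is one. At an even iterate no symmetry relates them. In this section we compare them by following the successive doublings.

We say that a chord $y$ of length $c$ \emph{kills} if the composition
\[
C_*(y)\subset H_*(X_{c+},X_{c-})\longrightarrow\HH_*(c-)
\]
is non-zero. At a visible level some chord kills. A chord of rank one that kills has degree $d(c-)$.

\begin{lem}\label{lem:BU}
Let $y$ have length $c$. Suppose that $y$ and $y^2$ have rank one, and let $m$ be the degree of $y^2$.
\begin{enumerate}
\item If $y$ does not kill, neither does $y^2$.
\item If $y$ kills, then $m\leq d(2c-)$, and $y^2$ kills when equality holds.
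\end{enumerate}
\end{lem}

\begin{proof}
Use a reduction with $a_0>2c$. Let $(W,W')$ be the cone over an invariant local pair of $y^2$. Then $W'\subset Y:=Y_a$ for some $a$ slightly less than $2c$. Under $I_2$, the fixed pair $(W^\tau,W'^\tau)$ is the cone over a local pair of $y$, and $(V^\tau,Y^\tau)$ has homology $\HH_*(c-)$. In the notation of Appendix~\ref{app:smith}, restriction gives a commutative diagram
\[
\begin{array}{ccc}
H_G^*(V,Y)&\longrightarrow&H_G^*(W,W')\\[2pt]
\downarrow&&\downarrow\\[2pt]
H^*(V^\tau,Y^\tau)[e]&\longrightarrow&H^*(W^\tau,W'^\tau)[e].
\end{array}
\]
By Theorem~\ref{thm:sphere} and Proposition~\ref{prop:smith}(2), all four modules are free of rank one over $\F[e]$, and the vertical maps are injective. A non-zero map between such modules is injective. So the upper map is non-zero if and only if the lower one is, that is, if and only if $y$ kills.

The generators in the upper row have degrees $d=d(2c-)$ and $m$. If the upper map is non-zero, it sends the first generator to $e^{d-m}$ times the second, and so $m\leq d$. Modulo $e$, the upper map is the ordinary restriction $H^*(V,Y)\to H^*(W,W')$. That restriction is non-zero exactly when $y^2$ kills. Both claims follow.
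\end{proof}

Call a visible level \emph{balanced} if it has two chords of rank one and of the same degree. By \eqref{eq:two}, the jump at a balanced level is one.

\begin{thm}\label{thm:jump}
Let $c$ be a visible level. The chords of length $c$ and positive rank belong to a single brake orbit $x$. Write $c=k\ell$.
\begin{enumerate}
\item We have $w(c)\leq\max\{1,\rho(x)\}$.
\item If $x$ is non-degenerate and $k$ is even, then $w(c)=1-|s(x)|$.
\item Suppose that $D-n\leq i(x_\pm^k)$ and $i(x_\pm^k)+\nu(x_\pm^k)\leq D-1$ for both signs. If $d(c-)=D-n$ or $d(c+)=D$, then $c$ is balanced.
\end{enumerate}
\end{thm}

\begin{proof}
Choose a brake orbit $x$ with a chord of length $c=k\ell$ and positive rank. Let $k_0$ be the largest odd divisor of $k$. We refer to $k_0,2k_0,4k_0,\dots,k$ as the stages. By \eqref{eq:two} there are two cases.

\smallskip
\emph{First case: one chord, say $x_+^k$, has rank two.} All other chords of length $c$ have rank zero. By Proposition~\ref{prop:local}(2), $x_-^{k_0}$ has rank zero, and hence so has its reverse $x_+^{k_0}$. Along the stages, the ranks of the iterates of $x_+$ are therefore $0,\dots,0,2,\dots,2$.

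Apply Proposition~\ref{prop:local}(4) at the first stage of rank two, and Proposition~\ref{prop:local}(3) at the later ones. The two degrees of $x_+^k$ differ by at most $\nu(x_+^k)-\nu(x_+^{k_0})-1$. By \eqref{eq:two} and \eqref{eq:rho}, $w(c)\leq\rho(x)$, which proves (1).

By (A1), a chord $y$ of rank two is degenerate and has neither $i(y)$ nor $i(y)+\nu(y)$ among its degrees. So this case does not occur under the hypotheses of (2) or (3).

\smallskip
\emph{Second case: two chords have rank one.} One of them belongs to $x$. By Proposition~\ref{prop:local}(2), the corresponding chord at stage $k_0$ has rank one, and so has its reverse. The same proposition shows that both $x_+^k$ and $x_-^k$ have positive rank. They are thus the two chords in question, and both iterates have rank one at every stage. Let $m_\pm(h)$ be the degree of $x_\pm^h$ at stage $h$.

At stage $k_0$ the chords are exchanged by $\tau$. They have equal degrees and both kill. Suppose that both kill at stage $h$. By Lemma~\ref{lem:BU}(2), $m_\pm(2h)\leq d(2h\ell-)$. Equality holds for at least one sign, because some chord kills. If the two degrees agree, both chords kill again. If they agree at every stage, $c$ is balanced and $w(c)=1$.

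Otherwise let $k_1$ be the first stage at which the degrees differ. It is even. Label the chords so that
\begin{equation}\label{eq:split}
m_-(k_1)<m_+(k_1).
\end{equation}
Then $x_-^{k_1}$ does not kill. By Lemma~\ref{lem:BU}(1), neither does $x_-^k$. Hence $x_+^k$ kills, and
\begin{equation}\label{eq:roles}
d(c-)=m_+(k),\qquad d(c+)=m_-(k)+1 .
\end{equation}
Put $\mu_\pm(h)=m_\pm(h)-i(x_\pm^h)$. By Proposition~\ref{prop:local}(3), the non-negative numbers
\begin{equation}\label{eq:monotone}
\mu_\pm(h)\qquad\text{and}\qquad\nu(x_\pm^h)-\mu_\pm(h)
\end{equation}
do not decrease along the stages. Together with \eqref{eq:even}, \eqref{eq:split} and \eqref{eq:rho}, this gives
\[
w(c)=m_-(k)-m_+(k)+1\leq m_-(k_1)-m_+(k_1)+1+\nu(x_-^k)-\nu(x_-^{k_1})\leq\rho(x).
\]
This completes the proof of (1).

For a non-degenerate orbit, $m_\pm(h)=i(x_\pm^h)$. If $s(x)=0$, the degrees agree at every stage. If $s(x)\neq0$ and $k$ is even, then $k_1=2k_0$, and \eqref{eq:roles} gives $w(c)=1-|s(x)|$. This proves (2).

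For (3) we show that \eqref{eq:split} is impossible. Suppose first that $d(c-)=D-n$. By \eqref{eq:roles}, $\mu_+(k)=0$ and $i(x_+^k)\leq i(x_-^k)$. By \eqref{eq:monotone} and \eqref{eq:even}, both statements also hold at stage $k_1$. Thus
\[
m_+(k_1)=i(x_+^{k_1})\leq i(x_-^{k_1})\leq m_-(k_1),
\]
a contradiction. Suppose next that $d(c+)=D$. Then $m_-(k)=(i+\nu)(x_-^k)\geq(i+\nu)(x_+^k)$. For the same reasons this holds at stage $k_1$. Thus $m_-(k_1)\geq(i+\nu)(x_+^{k_1})\geq m_+(k_1)$, again a contradiction.
\end{proof}

\section{Multiplicity and stability of brake orbits}\label{sec:main}

We now add up the jumps near a recurrent time, and then draw the consequences for Seifert's conjecture and for mechanical systems.

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $\Sigma\subset\R^{2n}$, $n\geq2$, be a reversible convex hypersurface with finitely many brake orbits. There are a set $\mathcal E$ of brake orbits with pairwise incommensurable periods and integers $w(x)$, $x\in\mathcal E$, such that
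\[
\sum_{x\in\mathcal E}w(x)=n
\]
and the following properties hold.
\begin{enumerate}
\item[(a)] $w(x)\leq\max\{1,\rho(x)\}$ for all $x\in\mathcal E$.
\item[(b)] Every non-degenerate brake orbit belongs to $\mathcal E$, and for it $w(x)=1-|s(x)|$.
\item[(c)] Call $x\in\mathcal E$ \emph{extremal} if its frequency is not a non-negative rational combination of the frequencies of the other orbits in $\mathcal E$. There are at least two extremal orbits. Each of them is irrationally elliptic and has $w(x)=1$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\mathcal E$ be the set of brake orbits $x$ such that $x_+^K$ or $x_-^K$ has positive rank. By \eqref{eq:periodic}, $K$ can be replaced here by any of its positive multiples. Non-degenerate orbits belong to $\mathcal E$. Two orbits of $\mathcal E$ with commensurable periods would share a visible level, which Theorem~\ref{thm:jump} excludes.

\smallskip
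\emph{Step 1: the shortest orbit.} Let $x_1$ be a brake orbit of least period. Its simple chords are global minima of $R$. So $i(x_1)=0$, and $\Cb_*(x_{1,\pm})$ is $\F$ in degree $0$. By Theorem~\ref{thm:jump}, no other brake orbit has the same period. By \eqref{eq:periodic}, whenever $k$ is prime to $K$ the level $k\ell_1$ is balanced, with degree $i(x_{1,\pm}^k)$.

Let $c<c'$ be consecutive visible levels. They have the degrees $d(c+)-1$ and $d(c+)$ respectively, and $c'-c\leq T_0$. If $c$ is large, \eqref{eq:window} shows that their brake orbits have the same $\sigma$. Hence all brake orbits that carry arbitrarily large visible levels have the same $\sigma$. This applies to $x_1$ and to the orbits in $\mathcal E$.

\smallskip
\emph{Step 2: the total jump.} Take $\eta$ as in Lemma~\ref{lem:rec} with $l_0=1$, and such that $2\eta<\ell_j-\ell_1$ for $j\neq1$. Let $T$ be $\eta$-recurrent and put $D=D_1$. By (R4), $D_j=D$ for every $x_j\in\mathcal E$.

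The last length of a chord before $T-\eta$ is $(k_1-1)\ell_1$, and the first after $T+\eta$ is $(k_1+1)\ell_1$. By Step 1, \eqref{eq:two}, (R1) and (R2),
\[
d(T+\eta)=i(x_{1,\pm}^{k_1+1})=D,\qquad d(T-\eta)=i(x_{1,\pm}^{k_1-1})+1\leq D-n .
\]
So there are visible levels between $T-\eta$ and $T+\eta$. They are precisely the distinct numbers $k_j\ell_j$ with $x_j\in\mathcal E$. The lowest of them has $d(T-\eta)$ among its degrees, and (R3) gives $d(T-\eta)\geq D-n$. Therefore
\begin{equation}\label{eq:total}
d(T-\eta)=D-n,\qquad d(T+\eta)=D .
\end{equation}

Fix one such $T$ and define $w(x_j)=w(k_j\ell_j)$ for $x_j\in\mathcal E$. These integers add up to $n$. Properties (a) and (b) are parts (1) and (2) of Theorem~\ref{thm:jump}.

By \eqref{eq:total}, (R3) and Theorem~\ref{thm:jump}(3), we also obtain the following for \emph{every} $\eta$-recurrent $T$. The lowest of the levels $k_j\ell_j$, $x_j\in\mathcal E$, is balanced with degree $D-n$, and the highest is balanced with degree $D-1$.

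\smallskip
\emph{Step 3: extremal orbits have weight one.} Let $x_j$ be extremal. By Farkas' lemma over $\Q$, there is a $\Q$-linear map $\varphi$ from the rational span of $\Xi$ to $\R$ with
\[
\varphi(1/\ell_j)>0,\qquad \varphi(1/\ell_h)\leq0\quad\text{for all other }x_h\in\mathcal E .
\]
Fix a small $\delta>0$. By Kronecker's theorem there are arbitrarily large $T$ for which every $T\xi$, $\xi\in\Xi$, is as close as we like to $\delta\varphi(\xi)$ modulo $1$. Such a $T$ is $\eta$-recurrent. Up to an arbitrarily small error,
\[
k_h\ell_h=T-\delta\,\ell_h\,\varphi(1/\ell_h)\qquad\text{for all }h .
\]
Thus $x_j$ gives the lowest level. Using $-\varphi$ we find a recurrent time $T'$ at which it gives the highest level. We mark the quantities attached to $T'$ with a prime.

By Step 2 both levels are balanced. By \eqref{eq:periodic} and \eqref{eq:even}, the level $k\ell_j$ is then balanced for every multiple $k$ of $K$. Hence $w(x_j)=1$.

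If $\mathcal E$ had one element, it would be extremal and we would get $n=1$. So $\mathcal E$ has at least two elements. Their frequencies are positive and pairwise incommensurable, so they generate a pointed rational cone of dimension at least two. This cone has at least two extreme rays, and each contains the frequency of an extremal orbit.

\smallskip
\emph{Step 4: extremal orbits are irrationally elliptic.} Keep the notation of Step 3 and drop the index $j$. The chord $x_+^k$ has degree $D-n$. By (R3), $i(x_+^k)=D-n$ and $\Cb_*(x_+^k)$ lies in degree $0$. The chord $x_+^{k'}$ has degree $D'-1$. By (R3), $(i+\nu)(x_+^{k'})=D'-1$ and $\Cb_*(x_+^{k'})$ lies in degree $\nu(x_+^{k'})$. The two normalized groups are equal by \eqref{eq:periodic}. So the nullity vanishes, and $i(x_+^{k'})=D'-1$.

Subtract the two instances of \eqref{eq:ceil}. The terms $\pi_+$ and the terms with rational $\beta$ cancel. We are left with
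\[
n-1=\sum_{\beta\notin\Q}c_\beta\Big[\big(\lceil k'\beta\rceil-m'_\beta\big)-\big(\lceil k\beta\rceil-m_\beta\big)\Big].
\]
Each square bracket is $0$ or $\pm1$. By \eqref{eq:cbeta},
\[
\sum_{\beta\in\BB\setminus\Q}\dim_\C\ker(P-e^{2\pi\ii\beta})\geq n-1 .
\]
These eigenspaces, their complex conjugates and the eigenvectors $z(0),z'(0)$ span $\C^{2n}$. So $x$ is irrationally elliptic.
\end{proof}

\subsection{Applications to Seifert's conjecture and to classical mechanics}

In the following statements $\Sigma\subset\R^{2n}$ is any reversible convex hypersurface, with $n\geq2$.

\begin{cor}\label{cor:three}
$\Sigma$ carries at least $\min\{n,3\}$ brake orbits. In particular, the convex Seifert conjecture holds in $\R^6$.
\end{cor}

\begin{proof}
We may assume that there are finitely many. By (c), $\mathcal E$ has at least two elements. If it has exactly two, both have weight one, and $n=2$.
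\end{proof}

\begin{cor}\label{cor:n}
$\Sigma$ carries at least $n$ brake orbits, unless some brake orbit $x$ has both of the following properties.
\begin{enumerate}
\item At least four multipliers of $x$, counted with algebraic multiplicity, are roots of unity of even order.
\item The frequency of $x$ is a positive rational combination of the frequencies of two or more brake orbits, each incommensurable with it.
\end{enumerate}
\end{cor}

\begin{proof}
If there are fewer than $n$ brake orbits, some $x\in\mathcal E$ has $w(x)\geq2$. By (a), $\rho(x)\geq2$. By (c), $x$ is not extremal.
\end{proof}

\begin{cor}\label{cor:elliptic}
Either $\Sigma$ carries infinitely many brake orbits, or it carries two irrationally elliptic brake orbits with incommensurable actions.
\end{cor}

\begin{proof}
This is contained in (c).
\end{proof}

\begin{cor}\label{cor:count}
Suppose that all brake orbits of $\Sigma$ are non-degenerate. Then their number is infinite or equal to
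\[
n+\sum_x|s(x)|,
\]
the sum being over all brake orbits. If moreover $\Sigma=-\Sigma$, there are exactly $n$ or infinitely many.
\end{cor}

\begin{proof}
Assume that the number is finite. By (b), every brake orbit lies in $\mathcal E$ and $\sum_x(1-|s(x)|)=n$.

If $\Sigma=-\Sigma$, then $-x$ is a brake orbit with the same period as $x$, so $-x=x$. The map $z\mapsto-z$ has no fixed point on $\Sigma$, and therefore exchanges $x_+$ and $x_-$. As $H''$ is even, $s(x)=0$.
\end{proof}

Consider finally a mechanical system with energy $\mathcal K(p)+U(q)$. Assume that $\mathcal K$ and $U$ are $C^2$ functions on $\R^n$ that tend to $+\infty$ at infinity and have positive definite Hessians, and that $\mathcal K$ is even with $\mathcal K(0)=0$. The Newtonian and the relativistic kinetic energies are examples. Every energy level $h>\min U$ is a reversible convex hypersurface. Its brake orbits are the oscillations between two rest points on the boundary of the Hill region $\{U\leq h\}$. The corollaries above give the following.

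\begin{cor}
At each energy $h>\min U$ such a system has at least $\min\{n,3\}$ brake orbits. It has at least $n$ if no brake orbit has four multipliers that are roots of unity of even order. If it has finitely many, two of them have a linearly stable Poincar\'e map.
\end{cor}

\begin{rem}\label{rem:open}
The case left open by Corollary~\ref{cor:n} reflects a real feature of involutions. The function $\xi^3-\xi|\eta|^2$ on $\R\times\R^r$ is invariant under $\eta\mapsto-\eta$. It has an isolated critical point of rank two, with degrees $1$ and $r$, while its restriction to the fixed line has rank zero. So Proposition~\ref{prop:local}(4) is sharp, and our argument allows one degenerate even iterate to produce the jump of $r$ distinct brake orbits. We do not know whether this can happen on a convex hypersurface with finitely many brake orbits.
\end{rem}

\appendix

\section{On critical groups}\label{app:critical}

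We recall the facts from the theory of Gromoll and Meyer \cite{GM69} that are used above. For functions of class $C^2$ see \cite[Chapter 8]{MW89} and \cite[Chapter I]{Cha93}.

Let $v$ be an isolated critical point of a $C^2$ function $f$ on an open subset of a Euclidean space, with value $c$, Morse index $i$ and nullity $\nu$. For $R|_S$ we use the chart $v+v^\perp$. The critical group is
\[
C_*(f,v)=H_*\big(\{f\leq c\},\{f\leq c\}\setminus\{v\}\big).
\]
Let $\mathcal N=\ker f''(v)$. For small $\xi\in\mathcal N$ there is a unique small $h(\xi)\in\mathcal N^\perp$ with $\nabla f(v+\xi+h(\xi))\in\mathcal N$. The \emph{reduced function} $\bar f(\xi)=f(v+\xi+h(\xi))$ is $C^2$.

\begin{itemize}
\item[(A1)] $C_*(f,v)\cong C_{*-i}(\bar f,0)$. This group has finite rank and is supported in $[i,i+\nu]$. If it is non-zero in degree $i$ or in degree $i+\nu$, then $0$ is respectively a local minimum or a local maximum of $\bar f$, and the rank is one. If $\nu=0$, the rank is one.

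\item[(A2)] If $\nabla f$ is tangent to an affine subspace through $v$, the reduced function of the restriction of $f$ is the restriction of $\bar f$. If $f$ is invariant under an isometric involution fixing $v$, so is $\bar f$. Both facts follow from the uniqueness of $h$.

\item[(A3)] Choose $\delta$ small, then $\lambda$ large, and then $\varepsilon$ small. The open sets
\[
W=\big\{u\text{ near }v:\ |f(u)-c|<\varepsilon,\ |u-v|^2+\lambda(f(u)-c)<\delta\big\},\qquad W'=W\cap\{f<c-\varepsilon/2\}
\]
form a \emph{local pair}. The negative gradient flow can leave $W$ only through the level $c-\varepsilon$, and $H_*(W,W')\cong C_*(f,v)$. The inclusions of the local pairs induce the splitting \eqref{eq:sum}. For an involution as in (A2) the pair is invariant, and its fixed set is a local pair for the restricted function.
\end{itemize}

\section{On involutions and Borel cohomology}\label{app:smith}

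We need a graded form of the classical Smith inequality; see \cite{AP93} for background. Let $G=\Z/2$ act linearly on a finite-dimensional real vector space, with fixed subspace of codimension $r$. Let $(W,W')$ be a pair of invariant open subsets, and let $(F,F')$ be its fixed pair. The Borel cohomology $H_G^*(W,W')$ is a graded module over $H^*(BG)=\F[e]$, where $\deg e=1$, and $H_G^*(F,F')=H^*(F,F')[e]$.

\begin{prop}\label{prop:smith}
Suppose that $H^*(W,W')$ has finite rank $b$, and let $b^F$ be the rank of $H^*(F,F')$.
\begin{enumerate}
\item $b\geq b^F$ and $b\equiv b^F\pmod2$.
\item Suppose that $b=b^F$. Then $H_G^*(W,W')$ is free, it reduces modulo $e$ to $H^*(W,W')$, and it restricts injectively to $H_G^*(F,F')$. If $\mu_t$ and $\mu_t'$ are the degrees of $H^*(F,F')$ and $H^*(W,W')$ in increasing order, then $\mu_t\leq\mu_t'\leq\mu_t+r$.
\item If $b=2$ and $b^F=0$, the two degrees of $H^*(W,W')$ differ by at most $r-1$.
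\end{enumerate}
\end{prop}

\begin{proof}
Let $j^*$ be the restriction to the fixed pair, and let $j_!$ be the Gysin map, which raises degrees by $r$. The set $F$ is the transverse zero set of the projection of $W$ to the $(-1)$-eigenspace, and that representation has Euler class $e^r$. So both $j^*j_!$ and $j_!j^*$ are multiplication by $e^r$. It follows that $\ker j^*$ is the torsion submodule, and that $e^r$ annihilates the kernel and the cokernel of $j^*$.

The Gysin sequence of the double cover in the Borel construction reads
\[
\cdots\to H_G^{m-1}(W,W')\xrightarrow{\,e\,}H_G^m(W,W')\to H^m(W,W')\to H_G^m(W,W')\xrightarrow{\,e\,}\cdots .
\]
It shows that $H_G^*(W,W')$ is finitely generated, hence a direct sum of cyclic modules. A free summand generated in degree $m$ contributes one class of degree $m$ to $H^*(W,W')$. A summand $\F[e]/(e^h)$ generated in degree $m$ contributes two classes, of degrees $m$ and $m+h-1$. By the first paragraph there are $b^F$ free summands, and $h\leq r$ in every torsion summand. This proves (1), (3) and the first part of (2).

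An injective degree-preserving map between graded free modules of the same rank has non-zero determinant. A non-zero term of the determinant matches each generator of the source with a generator of the target of no greater degree. Apply this to $j^*$, and to $j_!$ after shifting degrees by $r$, to obtain the inequalities in (2).
\end{proof}

\end{document}
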